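\documentclass[11pt,a4paper]{article}
\usepackage{a4wide}
\usepackage[british]{babel}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{setup}[thm]{Set-up}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Qbar}{\overline{\QQ}}
\newcommand{\Fbar}{\overline{\FF}}
\newcommand{\rhobar}{\overline{\rho}}
\newcommand{\pibar}{\overline{\pi}}
\newcommand{\sbar}{\overline{s}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\Gsc}{G_{\mathrm{sc}}}
\DeclareMathOperator{\Gal}{Gal}
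\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\cl}{cl}

\begin{document}

\title{Groups of Lie type and the inverse Galois problem over $\FF_p(t)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Fix a prime $p$ and a Lie type $X$, twisted or not, other than those of Suzuki and Ree. We prove that for every $d\ge 1$ the simple group $X(\ell^d)$ is the Galois group of a regular extension of $\FF_p(t)$ for a set of primes $\ell$ of positive density. We also prove that for every prime $\ell$ outside an explicit finite set, $X(\ell^k)$ is such a Galois group for infinitely many~$k$. The extensions are tame and ramify at no more than two places.

They are cut out by residual Galois representations of cusp forms. To obtain the twisted groups, we compute the dimension of a space of cusp forms exactly and find that it is prime to~$6$. This forces some eigenform to be Galois conjugate to its image under a graph automorphism.
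\end{abstract}

\section{Introduction}

The regular inverse Galois problem in characteristic $p$ asks whether every finite group is the Galois group of an extension of $\FF_p(t)$ in which $\FF_p$ is algebraically closed. We call such a group \emph{regular over $\FF_p(t)$}. It is then a Galois group over every Hilbertian field of characteristic~$p$. Our aim is to realise, for a \emph{fixed} prime~$p$, simple groups of a fixed Lie type over fields $\FF_{\ell^d}$ with $\ell\ne p$ and $d$ arbitrary.

A given finite group is regular over $\FF_q(t)$ when $q$ is large in terms of the group (\cite{FV}, \cite{Pop}), but this says nothing about a fixed constant field. Groups of Lie type in the characteristic $p$ itself are accessible through Lang's isogeny and Frobenius modules (\cite{Nori}, \cite{AM}). For $\ell\neq p$ one can reduce modulo $p$ the covers given by the rigidity method~\cite{MM}. In the realisations of that kind known to us, $d$ is bounded once $p$ and the type are fixed.

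Over $\QQ$, unbounded exponents have been reached with automorphic forms. For fixed $\ell$ and infinitely many exponents this was done by Wiese~\cite{Wi} in type $A_1$ and by Khare, Larsen and Savin \cite{KLS1}, \cite{KLS2} in types $B_n$, $C_n$ and~$G_2$. For a fixed exponent and a positive density of $\ell$ it was done by Dieulefait and Wiese~\cite{DW} in type $A_1$ and by Arias-de-Reyna, Dieulefait, Shin and Wiese \cite{ADW}, \cite{ADSW} in type~$C_n$. Several of these results leave open whether one obtains the simple group or an extension of it by a diagonal automorphism. Over $\FF_p(t)$ we treat both directions for all Chevalley and Steinberg groups, and we obtain the simple group itself.

The proof has three steps.
\begin{enumerate}[(1)]
\item We choose a tame local condition at one place $v$. Inertia acts through an element $s$ of a maximal torus, and Frobenius acts on $s$ as a Coxeter element. This is a version of the induced local conditions of \cite{Wi} and~\cite{KLS1}. The order of $s$ is chosen so that the class of $s$ has a prescribed symmetry under the Galois action and graph automorphisms.

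\item We count the cusp forms with this local condition that are Steinberg at infinity and unramified elsewhere. For a suitable degree of $v$ their number is $1$ modulo~$6$. Hence the symmetry of $s$ is inherited by at least one eigenform. This step produces the twisted groups.

\item We determine the residual images. They are large by a theorem of Larsen and Pink, as in~\cite{KLS1}. Their fields of definition are found by comparing the symmetries of the residual representations with those in characteristic zero, as is done for inner twists in \cite[Section~4]{ADW}.
\end{enumerate}

\subsection*{Statement of the results}

By a \emph{Lie type} we mean one of
$$A_n,\ B_n,\ C_n,\ D_n,\ G_2,\ F_4,\ E_6,\ E_7,\ E_8,\ {}^2\!A_n,\ {}^2\!D_n,\ {}^3\!D_4,\ {}^2\!E_6,$$
with $n$ fixed. We write $X(q)$ for the simple group of type $X$ with parameter~$q$, so that ${}^2\!A_n(q)=\mathrm{PSU}_{n+1}(q)$. The Suzuki and Ree groups, which exist only in characteristics $2$ and~$3$, are not treated.

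\begin{thm}\label{thm:main1}
Let $p$ be a prime, $X$ a Lie type and $d\ge1$. There is a set of primes $\ell$ of positive density for which $X(\ell^d)$ is regular over $\FF_p(t)$.
\end{thm}

For instance, this applies to $E_8(\ell^d)$, $\mathrm{PSL}_3(\ell^d)$ and $\mathrm{PSU}_3(\ell^d)$ over $\FF_2(t)$. In the second result $\ell$ is fixed. Let $W$ be the Weyl group and $h$ the Coxeter number of the absolute root system of~$X$. Call a prime $\ell\ne p$ \emph{large} if the order of $p$ modulo $\ell$ exceeds $2h|W|$. All but finitely many primes are large.

\begin{thm}\label{thm:main2}
Let $p$ be a prime, $X$ a Lie type and $\ell$ a large prime. For every $D\ge1$ there is a multiple $k$ of $D$ such that $X(\ell^k)$ is regular over $\FF_p(t)$.
\end{thm}

In both theorems the extensions are tamely ramified, and unramified outside $\infty$ and one further place. For untwisted types we can also handle the remaining primes, at the cost of a bounded extension of constants.

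\begin{thm}\label{thm:main3}
Let $p\ne\ell$ be primes and $X$ an untwisted Lie type. Let $z$ be the index of the root lattice in the weight lattice. For every $D\ge 1$ there is a multiple $k$ of $D$ such that $X(\ell^k)$ is regular over $\FF_{p^z}(t)$. In particular, for $X=G_2,F_4,E_8$ the conclusion of Theorem~\ref{thm:main2} holds for every $\ell\ne p$.
\end{thm}

The three steps occupy Sections \ref{sec:types}, \ref{sec:count} and~\ref{sec:image}, and the theorems are proved in Section~\ref{sec:IGP}. Besides standard facts on reductive groups, we use the theorem of Larsen and Pink (Theorem~\ref{thm:LP}) and the Langlands parametrisation of V.~Lafforgue, with its local properties due to Genestier--Lafforgue and Eteve (Theorem~\ref{thm:Laf}).

\section{Local types with a prescribed symmetry}\label{sec:types}

In this section we fix the notation and construct the element~$s$. The main result is Proposition~\ref{prop:type}.

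\begin{setup}\label{setup}
\begin{itemize}
\item $\Phi$ is a reduced irreducible root system of rank $n$ with a fixed base, and $W$, $h$, $z$ are as above. The group $A=\Aut(\Phi)$ is the semi-direct product of $W$ and the group of graph automorphisms.

\item $G$ is the pinned adjoint Chevalley group of type $\Phi$, with maximal torus $T$, cocharacter lattice $Y$ and simply connected cover~$\Gsc$. For a geometric point $g$ of $G$, we write $\cl(g)\in T/W$ for the class of its semisimple part.

\item $H$ is the split group over $\FF_p$ dual to~$G$. It is simply connected.

\item $\theta$ is a graph automorphism, of order $a\in\{1,2,3\}$, and $X={}^a\Phi$.

\item $\Fr$ is the $\ell$-th power Frobenius on points over~$\Fbar_\ell$. For a graph automorphism $\theta_1$ and $\varphi=\theta_1\Fr^k$, let $S(\theta_1,\ell^k)$ be the image of $\Gsc^\varphi$ in~$G^\varphi$. Its index divides $z$ and is prime to~$\ell$. If $\ell^k\ge4$, it is simple and is the derived group of~$G^\varphi$. It is isomorphic to $X(\ell^k)$ if $\theta_1$ has order~$a$.

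\item $g_\infty\in T(\ZZ[1/p])$ is the element on which every simple root takes the value~$p$.
\end{itemize}
\end{setup}

\begin{thm}[{\cite[Theorem 0.5]{LP}}]\label{thm:LP}
There is a representation of $G$ on a free $\ZZ$-module $V$ of finite rank with the following property. Let $\Gamma\subset G(\Fbar_\ell)$ be a finite subgroup such that every $\Gamma$-stable subspace of $V\otimes\Fbar_\ell$ is $G$-stable. Then $(G^\varphi)^{\mathrm{der}}\subseteq\Gamma\subseteq G^\varphi$ for some Frobenius map $\varphi$ of $G_{\Fbar_\ell}$.
\end{thm}

Recall that, up to conjugation, a Frobenius map is either of the form $\theta_1\Fr^k$, or of Suzuki--Ree type. In the second case $\ell\le3$ and $\varphi^2=\Fr^k$ with $k$ odd.

Fix such a~$V$. Consider the $A$-stable set of characters of $T$ formed by $0$, the roots, and the $A$-translates of the weights of~$V$. Let $\Lambda$ be the finite set of its non-zero differences. We call a geometric point $s$ of $T$ \emph{generic} if $\mu(s)\ne1$ for all $\mu\in\Lambda$. A generic element is regular and separates the roots. So its stabiliser in $A$ is trivial and its centraliser in $G$ is~$T$. It also separates the weights of~$V$, so every $s$-stable subspace of $V$ is $T$-stable.

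\begin{defi}\label{defi:type}
Let $e\ge1$ and $Q=p^e$. A \emph{type of degree $e$} is a generic element $s\in T(\Qbar)$, of finite order prime to $z\,|H(\FF_p)|$, such that $s^Q=w(s)$ for some Coxeter element $w\in W$.
\end{defi}

The groups $A$ and $\Gal(\Qbar/\QQ)$ act on the types of degree~$e$, and the two actions commute. Coxeter elements are used because of the following property.

\begin{lem}\label{lem:coxeter}
A subgroup $W'\subseteq W$ that is generated by reflections and contains a Coxeter element $w$ is equal to~$W$.
\end{lem}

\begin{proof}
As $w$ fixes no non-zero vector, it is a product of $n$ reflections of $W'$ \cite[Lemma~2]{Ca}. The Hurwitz action on the factorisations of $w$ into $n$ reflections of $W$ is transitive \cite[Proposition~1.6.1]{Be}. So all these factorisations generate the same group, which is~$W$.
\end{proof}

The next lemma supplies the prime factors of the order of~$s$.

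\begin{lem}\label{lem:primes}
Let $\ell\ne p$ be a prime, $M\ge1$ and $\kappa,\nu\in\mu_M$. There are infinitely many primes $r\equiv1\pmod M$ with a place $\fr$ of $\Qbar$ above $r$ such that the reductions of $p/\kappa$ and $\ell/\nu$ modulo $\fr$ have orders prime to~$M$.
\end{lem}

\begin{proof}
Put $N=4p\ell M$, $K=\QQ(\mu_N)$ and $L=K((p/\kappa)^{1/N},(\ell/\nu)^{1/N})$. Note that $K$ contains $\sqrt p$ and~$\sqrt\ell$. Let $b$ be a prime dividing~$N$. We claim that $\mu_{bN}\not\subset L$.

Otherwise Kummer theory gives $\zeta_b\in(p/\kappa)^i(\ell/\nu)^jK^{\times N}$ for some $i,j$, where $\zeta_b$ is a primitive $b$-th root of unity. Then the real radical $(p^i\ell^j)^{1/N}$ generates an abelian extension of~$\QQ$, so its square is rational. Thus $N/2$ divides $i$ and~$j$. It follows that $\kappa^i=\nu^j=1$ and $p^i\ell^j\in K^{\times N}$. So $\zeta_b\in K^{\times N}$, which is false.

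Hence $L(\mu_{bN})/L$ has degree $b$ for each prime $b\mid N$. Some $\sigma\in\Gal(\Qbar/L)$ is therefore non-trivial on all these fields. By Chebotarev's theorem there are infinitely many $r$ with a place $\fr$ whose Frobenius acts on them as~$\sigma$. For such $r$, the number $(r-1)/N$ is an integer prime to~$N$, and $p/\kappa$ and $\ell/\nu$ are $N$-th powers in~$\FF_r^\times$.
\end{proof}

\begin{prop}\label{prop:type}
Let $\ell\ne p$ be a prime and let $c,D,M_0\ge1$. There are an integer $e\equiv c\pmod{cM_0}$ and a type $s$ of degree~$e$, of order prime to~$\ell$, with the following properties.
\begin{enumerate}[(a)]
\item\label{type:a} There is $j\ge1$ such that $s^{\ell^j}$ is $W$-conjugate to~$\theta(s)$.
\item\label{type:b} If $s^{\ell^k}=\gamma(s)$ with $k\ge1$ and $\gamma\in A$, then $D\mid k$ and $\gamma\in W\theta^{k/D}$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $w$ be a Coxeter element. Then $\theta w\theta^{-1}$ is also one, so it is $W$-conjugate to~$w$. Hence some $\gamma_0\in W\theta$ commutes with~$w$. Choose common eigenvectors $y_1,\dots,y_n\in Y\otimes\ZZ[\mu_{|A|}]$ forming a basis of $Y\otimes\Qbar$, and put $y_{n+i}=y_i$. Write
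$$wy_i=\xi_iy_i,\qquad\gamma_0y_i=\eta_iy_i\qquad(1\le i\le 2n).$$
Choose roots of unity $\kappa_i,\nu_i$ with $\kappa_i^c=\xi_i$ and $\nu_i^D=\eta_i$, in such a way that $\nu_{n+i}/\nu_i$ has order $D$ for $i\le n$. Let $M$ be a common multiple of $M_0$, $|A|$ and the orders of all $\kappa_i$ and~$\nu_i$.

Apply Lemma~\ref{lem:primes} to each pair $(\kappa_i,\nu_i)$. We obtain distinct primes $r_1,\dots,r_{2n}$ with places~$\fr_i$. We may take them so large that they do not divide $\ell z|H(\FF_p)|$, and that no non-zero member of the finite collection
\begin{equation}\label{eq:finite}
\mu(y_i)\quad(\mu\in\Lambda),\qquad\gamma y_i-\zeta y_i\quad(\gamma\in A,\ \zeta\in\mu_M)
\end{equation}
vanishes modulo~$\fr_i$. The reduction $\overline y_i$ of $y_i$ lies in $Y/r_iY$. Evaluate it at a primitive $r_i$-th root of unity to get $s_i\in T(\Qbar)$, and put $s=s_1\cdots s_{2n}$. Every $\mu\in\Lambda$ is non-zero on some~$y_i$, so $s$ is generic.

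Let $e=ce'$, where $e'\equiv1\pmod M$ and $e'$ is divisible by the order of $p/\kappa_i$ modulo $\fr_i$ for all~$i$. Then $p^e\equiv\xi_i\pmod{\fr_i}$, so $s^{p^e}=w(s)$ and $s$ is a type of degree~$e$. In the same way there is $j=Dj'$ with $\ell^j\equiv\eta_i\pmod{\fr_i}$ for all~$i$. Then $s^{\ell^j}=\gamma_0(s)$, which proves~(\ref{type:a}).

Suppose that $s^{\ell^k}=\gamma(s)$. Then $\gamma\overline y_i=\ell^k\overline y_i$, so the order of $\ell^k$ modulo $r_i$ divides~$M$. As $\ell/\nu_i$ has order prime to~$M$, we get $\ell^k\equiv\nu_i^k\pmod{\fr_i}$. By the condition on~\eqref{eq:finite}, the equality $\gamma y_i=\nu_i^ky_i$ holds in characteristic zero. Comparing $i$ with $n+i$ gives $D\mid k$. Then $\gamma y_i=\eta_i^{k/D}y_i$ for all~$i$, that is, $\gamma=\gamma_0^{k/D}$.
\end{proof}

\section{Counting cusp forms}\label{sec:count}

In this section we attach a space of cusp forms to a type and compute its dimension. Let $F=\FF_p(t)$, with ring of ad\`eles $\mathbb A$, and write $\calO_x\subset F_x$ for the completions at a place~$x$. We start at the place~$\infty$.

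Let $B$ and $B^-$ be opposite Borel subgroups of~$H$, and let $I\subset H(\calO_\infty)$ be the preimage of $B(\FF_p)$. Then $\calC=H(F_\infty)/I$ is the set of chambers of the Bruhat--Tits building. It contains the finite building $\calR=H(\FF_p)/B(\FF_p)$. A function on $\calC$ or $\calR$ is \emph{harmonic} if, for every panel, its sum over the $p+1$ chambers containing that panel is zero. The harmonic $\Qbar$-valued functions on $\calR$ form the Steinberg representation $\St_p$ of $H(\FF_p)$.

The following lemma is a version of the Solomon--Tits theorem for twin buildings. For $\mathrm{GL}_2$, compare~\cite{Te}.

\begin{lem}\label{lem:harmonic}
Let $E$ be a finite-dimensional representation of $\Delta=H(\FF_p[t])$ over~$\Qbar$. The space of $\Delta$-equivariant harmonic functions $\calC\to E$ has dimension $\dim\Hom_{H(\FF_p)}(\St_p,E)$.
\end{lem}

\begin{proof}
Let $\Delta_1$ be the kernel of the map $\Delta\to H(\FF_p)$ given by $t\mapsto0$, and let $I^-$ be the preimage of $B^-(\FF_p)$. By the Birkhoff decomposition, each chamber $\fc$ lies in $I^-\omega I/I$ for a unique element $\omega=\delta(\fc)$ of the affine Weyl group. On the chambers containing a given panel, $\delta$ takes two values, and the longer one is taken exactly once. This is a basic property of the codistance in the twin building of $H(\FF_p[t,t^{-1}])$, see~\cite{AB}. Put $\calC_1=\delta^{-1}(1)$.

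We claim that every function $f_1:\calC_1\to E$ has a unique harmonic extension to~$\calC$. Uniqueness follows by induction on the length of~$\delta(\fc)$. For existence, let $\Omega(\fc)$ be the finite set of those $\fc'\in\calC_1$ whose Weyl distance to $\fc$ is~$\delta(\fc)$, and put
$$f(\fc)=(-1)^{\mathrm{length}(\delta(\fc))}\sum_{\fc'\in\Omega(\fc)}f_1(\fc').$$
Let $\fc_0,\dots,\fc_p$ be the chambers containing a panel, with $\delta(\fc_0)$ the longer value. Then $\Omega(\fc_0)$ is the disjoint union of $\Omega(\fc_1),\dots,\Omega(\fc_p)$, according to the projection of $\fc'$ to the panel. So $f$ is harmonic. The same argument applies to $\calR$ and $\calR\cap\calC_1$.

The group $I^-\cap I=(B^-\cap B)(\FF_p)$ is the stabiliser of the base chamber in $I^-=\Delta_1\rtimes B^-(\FF_p)$. So $\Delta_1$ acts freely on~$\calC_1$, and $\calR\cap\calC_1$ is a set of representatives for the orbits. Hence restriction is an isomorphism from the $\Delta_1$-equivariant harmonic functions $\calC\to E$ to the harmonic functions $\calR\to E$. It commutes with $H(\FF_p)$. Taking invariants gives the lemma, as $\St_p$ is self-dual.
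\end{proof}

Now let $s$ be a type of degree~$e$, let $Q=p^e$, and fix an embedding $\Fbar_p^\times\hookrightarrow\Qbar^\times$. By duality, $s$ defines a character $\chi$ of $C(\FF_Q)$, where $C\subset H$ is a Coxeter torus over~$\FF_Q$. This character has the same order as $s$ and is in general position. By \cite[Theorems 6.8 and~8.3]{DL}, $\tau_s=\pm R_C(\chi)$ is an irreducible cuspidal representation of $H(\FF_Q)$. It depends only on the $W$-orbit of~$s$. Its conjugate by $\sigma\in\Gal(\Qbar/\QQ)$ is $\tau_{\sigma(s)}$, and its transform by the pinned automorphism of $H$ corresponding to $\theta$ is~$\tau_{\theta(s)}$.

Fix a finite place $v$ of $F$ of degree~$e$, and view $\tau_s$ as a representation of $H(\calO_v)$.

\begin{defi}
Let $\calA(s)$ be the space of functions $f:H(F)\backslash H(\mathbb A)\to\tau_s$ that are right invariant under $I$ and under $\prod_{x\ne v,\infty}H(\calO_x)$, are harmonic in the variable at~$\infty$, and satisfy $f(gk)=\tau_s(k)^{-1}f(g)$ for $k\in H(\calO_v)$.
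\end{defi}

These functions are cusp forms. Indeed, let $P$ be a proper standard parabolic subgroup with unipotent radical~$U$. By the Iwasawa decomposition it is enough to evaluate the constant term of $f$ along $P$ at points $g$ with $g_v\in P(F_v)$. The value is fixed by $U(\calO_v)$, so it is zero because $\tau_s$ is cuspidal.

\begin{prop}\label{prop:count}
There is an integer $M_0$, depending only on $\Phi$ and~$p$, such that the following holds for every type $s$ of degree~$e$.
\begin{enumerate}[(a)]
\item\label{count:a} If $e\equiv1\pmod{M_0}$, then $\dim\calA(s)\equiv1\pmod6$.
\item\label{count:b} If $|W|$ divides~$e$, then $\calA(s)\ne0$.
\end{enumerate}
\end{prop}

\begin{proof}
By strong approximation, $\calA(s)$ is the space of $\Delta$-equivariant harmonic functions $\calC\to\tau_s$, where $\Delta$ acts through reduction modulo~$v$. Lemma~\ref{lem:harmonic} gives
$$\dim\calA(s)=\dim\Hom_{H(\FF_p)}(\St_p,\tau_s).$$
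The centraliser $Z_g$ of a semisimple element $g\in H$ is connected, as $H$ is simply connected. The Steinberg character $\St_q$ of $H(\FF_q)$ vanishes off the semisimple elements. On these it equals $\pm|Z_g(\FF_q)|_p$, with a sign determined by the $\FF_q$-rank of~$Z_g$. Moreover $\St_Q\otimes\tau_s=\Ind_{C(\FF_Q)}^{H(\FF_Q)}\chi$ by \cite[Proposition~7.3]{DL}. Therefore
\begin{equation}\label{eq:sum}
\dim\calA(s)=\frac1{|H(\FF_p)|}\sum_{(g,y)}\frac{\St_p(g)}{\St_Q(g)}\cdot\frac{|Z_g(\FF_Q)|}{|C(\FF_Q)|}\,\chi(y),
\end{equation}
where $g\in H(\FF_p)$ and $y\in C(\FF_Q)$ are conjugate in $H(\FF_Q)$. In each term $\chi(y)=1$, because the order of $\chi$ is prime to $|H(\FF_p)|$. Also $g^p$ is conjugate to $g$ over $\Fbar_p$, so $y^p$ is $W$-conjugate to~$y$. Hence
\begin{equation}\label{eq:y}
y^{p^{|W|}}=y.
\end{equation}

(\ref{count:a}) Let $e\equiv1\pmod{|W|}$. We can take $C$ to be defined over~$\FF_p$, with Frobenius $y\mapsto w(y^p)$ for a Coxeter element~$w$. An element $y$ in~\eqref{eq:sum} is fixed by the $e$-th power of this map, and by~\eqref{eq:y} also by its $|W|$-th power. So $y\in C(\FF_p)$. By Lang's theorem, the $g$ paired with $y$ are exactly its conjugates in $H(\FF_p)$.

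The group $Z_y$ splits over the extension of $\FF_p$ of degree~$|W|$. So Frobenius and its $e$-th power act in the same way on the based root datum of~$Z_y$. This has two consequences. First, $\St_p(y)$ and $\St_Q(y)$ have the same sign. Second, the prime-to-$p$ part of $|Z_y(\FF_Q)|$ equals $P_y(Q)$, where $P_y$ is an integer polynomial with constant term $\pm1$ that is the same for all $e\equiv 1\pmod{|W|}$. Likewise $|C(\FF_Q)|=P(Q)$ for such a polynomial~$P$. Now \eqref{eq:sum} becomes
$$\dim\calA(s)=R(Q),\qquad\text{where}\quad R(x)=\sum_{y\in C(\FF_p)}\frac{P_y(x)}{P_y(p)\,P(x)}.$$
The sum has $P(p)$ terms, so $R(p)=1$.

Let $b\in\{2,3\}$. If $b=p$, then the denominators are $p$-adic units and $R(Q)\equiv R(p)\pmod p$. If $b\ne p$, then $R$ is $b$-adically continuous at~$p$. So there is $i$ such that $Q\equiv p\pmod{b^i}$ implies $R(Q)\equiv1\pmod b$. This congruence for $Q$ holds when $e\equiv1\pmod{(b-1)b^i}$. Take for $M_0$ a common multiple of $|W|$ and these moduli.

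(\ref{count:b}) The Frobenius of $C$ over $\FF_Q$ is $y\mapsto w(y^Q)$. If $|W|$ divides $e$, then $y^Q=y$ by~\eqref{eq:y}, so $w(y)=y$. As $Z_y$ is connected, the stabiliser of $y$ in $W$ is the Weyl group of~$Z_y$. By Lemma~\ref{lem:coxeter} it is all of~$W$, so $y$ is central. Thus every term of \eqref{eq:sum} is positive, and the term $g=y=1$ is present.
\end{proof}

The spherical Hecke algebras at the places $x\ne v,\infty$ act on~$\calA(s)$. The half sum of the positive roots of $H$ is a character of its maximal torus, so the Satake isomorphisms are defined over~$\QQ$. An \emph{eigensystem} is a family $\pi=(\pi_x)_{x\ne v,\infty}$ of points of $(T/W)(\Qbar)$. Let $m(s,\pi)$ be the dimension of the corresponding generalised eigenspace of~$\calA(s)$. We say that $\pi$ \emph{has type $s$} if $m(s,\pi)>0$. By transport of structure,
\begin{equation}\label{eq:equivariance}
m(\sigma s,\sigma\pi)=m(s,\pi)=m(\theta s,\theta\pi)\qquad\text{for }\sigma\in\Gal(\Qbar/\QQ).
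\end{equation}
In particular, an eigensystem of type $s$ has a finite Galois orbit and is defined over a number field. The dimension count lets us pass from a symmetry of $s$ to a symmetry of~$\pi$.

\begin{prop}\label{prop:symmetry}
Let $s$ be a type of degree $e\equiv1\pmod{M_0}$, and let $\sigma\in\Gal(\Qbar/\QQ)$ be such that $\sigma(s)$ is $W$-conjugate to~$\theta(s)$. Then there are an eigensystem $\pi$ of type $s$ and an integer $N\ge1$ prime to $a$ such that $\sigma^N\pi=\theta^N\pi$.
\end{prop}

\begin{proof}
By~\eqref{eq:equivariance}, $\theta^{-1}\sigma$ permutes the eigensystems of type $s$ and preserves their multiplicities. The multiplicities add up to a number prime to~$6$. Since $a\in\{1,2,3\}$, some orbit has length $N$ prime to~$a$.
\end{proof}

\section{Images of the residual representations}\label{sec:image}

In this section we show that the residual representations attached to an eigensystem have large image. Let $\calG_F$ be the absolute Galois group of~$F$. We first state what we use about the Langlands parametrisation.

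\begin{thm}\label{thm:Laf}
Let $\ell\ne p$ and let $\Pi$ be an irreducible cuspidal automorphic representation of $H(\mathbb A)$ over~$\Qbar_\ell$.
\begin{enumerate}[(a)]
\item There is a continuous homomorphism $\rho:\calG_F\to G(\Qbar_\ell)$, defined over a finite extension of~$\QQ_\ell$, with the following property. If $\Pi_x$ is unramified, then $\rho$ is unramified at $x$ and $\cl(\rho(\Frob_x))$ is the Satake parameter of~$\Pi_x$.
\item At every place $x$, the semisimplification of the restriction of $\rho$ to the Weil group depends only on~$\Pi_x$. This local parameter is compatible with normalised parabolic induction and with class field theory.
\item If $\Pi_v$ is compactly induced from the representation $\tau_s$ of $H(\calO_v)$, then its local parameter is tame and maps inertia onto a conjugate of~$\langle s\rangle$.
\end{enumerate}
\end{thm}

Part (a) is due to V.~Lafforgue~\cite{La}, and (b) to Genestier and Lafforgue \cite[Th\'eor\`eme~0.1]{GL}. Part (c) is a special case of Eteve's computation of depth zero parameters for split groups over local function fields \cite[Theorem~2.3.9]{Et}. See also the introduction of~\cite{CF}, and \cite{LH} for the agreement with the parameters of Fargues and Scholze.

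For the rest of the section, let $s$ be a type of degree $e$ and order~$m$, and let $\pi$ be an eigensystem of type~$s$. Let $\lambda$ be a place of $\Qbar$ above a prime $\ell\nmid pm$. A bar denotes reduction modulo~$\lambda$. Note that $\sbar$ is generic.

\begin{lem}\label{lem:residual}
There is a continuous homomorphism $\rhobar:\calG_F\to G(\Fbar_\ell)$, tamely ramified and unramified outside $\{v,\infty\}$, such that:
\begin{enumerate}[(i)]
\item $\pi_x$ is $\lambda$-integral and $\cl(\rhobar(\Frob_x))=\pibar_x$ for $x\ne v,\infty$;
\item the image of inertia at $v$ is conjugate to $\langle\sbar\rangle$;
\item the image of inertia at $\infty$ is unipotent, and $\cl(\rhobar(\Frob_\infty))=\cl(\overline g_\infty)$.
\end{enumerate}
\end{lem}

\begin{proof}
Take an eigenform with eigensystem~$\pi$, and an irreducible summand $\Pi$ of the cuspidal representation generated by its coordinates. Then $\Pi_v$ contains $\tau_s$ or its dual $\tau_{s^{-1}}$, and is compactly induced from it. The representation $\Pi_\infty$ has an $I$-fixed vector on which the Iwahori--Hecke algebra acts by the sign character. So it is the Steinberg representation~\cite{Bo}. By Theorem~\ref{thm:Laf}(b), its local parameter is unramified with Frobenius class $\cl(g_\infty)$.

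The representation $\rho$ of Theorem~\ref{thm:Laf} can be conjugated into the integral points of $G$ over a finite extension of $\QQ_\ell$ \cite[Theorem~4.8]{BHKT}. Its reduction has the stated properties. It is tame at $\infty$ because the image of inertia is an $\ell$-group.
\end{proof}

Let $\Gamma$ be the image of~$\rhobar$. By Chebotarev's theorem,
\begin{equation}\label{eq:cheb}
\{\cl(g)\mid g\in\Gamma\}=\{\pibar_x\mid x\ne v,\infty\}.
\end{equation}
This set contains $\cl(\sbar)$. Hence no non-trivial graph automorphism fixes~$\pibar$, and none fixes~$\pi$.

Suppose that $\ell$ is large. Then $\ell>2h|W|>z$. Moreover $p^{|W|}$ has order greater than $2h$ modulo~$\ell$, so the value of a root on $\overline g_\infty^{\,|W|}$ is different from $1$ and determines the height of the root. Only the identity of $W$ preserves heights. So the centraliser of $\overline g_\infty^{\,|W|}$ is~$T$, and the same holds for~$\overline g_\infty$.

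\begin{prop}\label{prop:image}
Suppose that $\ell$ is large or that $|W|$ divides~$e$. Then $(G^\varphi)^{\mathrm{der}}\subseteq\Gamma\subseteq G^\varphi$ for some Frobenius map~$\varphi$.
\end{prop}

\begin{proof}
Conjugate $\rhobar$ so that the image of inertia at $v$ is~$\langle\sbar\rangle$. Let $J\subseteq G$ be the reduced stabiliser of a $\Gamma$-stable subspace of $V\otimes\Fbar_\ell$. By Theorem~\ref{thm:LP}, it suffices to show that $J=G$.

As $\sbar$ is generic, $J$ contains~$T$. So $J/J^0$ is a subquotient of~$W$. The homomorphism $\psi:\calG_F\to J/J^0$ induced by $\rhobar$ is unramified outside $\infty$ and tame at~$\infty$. The affine line over $\Fbar_p$ has no non-trivial connected tame covers, so $\psi$ factors through $\Gal(\Fbar_p/\FF_p)$. In particular $\psi(\Frob_v)=\psi(\Frob_\infty)^e$.

We claim that $\psi(\Frob_v)=1$. This is clear if $|W|$ divides~$e$. Suppose that $\ell$ is large, and let $g_sg_u$ be the Jordan decomposition of $\rhobar(\Frob_\infty)$. Then $g_u\in J^0$ since $\ell\nmid|W|$. The semisimple element $g_s^{|W|}$ lies in~$J^0$, hence in a maximal torus $T'$ of~$J^0$. Its centraliser in $G$ is a maximal torus, so it equals~$T'$. Thus $g_s\in T'\subseteq J^0$, which proves the claim.

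An arithmetic Frobenius at $v$ therefore gives an element of $J^0$ that conjugates $\sbar$ to $\sbar^{\,Q}=w(\sbar)$, with $w$ a Coxeter element. As $\sbar$ is generic, this element normalises $T$ and represents~$w$. The group $N_{J^0}(T)/T$ is the Weyl group of the reductive quotient of~$J^0$, so it is generated by reflections. By Lemma~\ref{lem:coxeter} it is~$W$. So the reductive quotient has $|\Phi|$ roots, and $J=G$ by dimension.
\end{proof}

It remains to remove the diagonal automorphisms.

\begin{lem}\label{lem:simple}
In Proposition~\ref{prop:image}, suppose that $\varphi=\theta_1\Fr^k$ with $\ell^k\ge4$, and put $S=S(\theta_1,\ell^k)$.
\begin{enumerate}[(a)]
\item\label{simple:a} The group $S$ is regular over $\FF_{p^z}(t)$.
\item\label{simple:b} If $\ell$ is large and $p$ is a square in $\FF_{\ell^k}$, then $\Gamma=S$, and $S$ is regular over $\FF_p(t)$.
\end{enumerate}
\end{lem}

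\begin{proof}
The order of $\Gamma/S$ divides $z$ and is prime to~$\ell m$. So $\calG_F\to\Gamma/S$ is everywhere unramified and cuts out a constant extension of degree dividing~$z$. As $S$ is perfect, it is the image of the absolute Galois group of $\FF_{p^z}(t)$. A Galois extension with non-abelian simple group contains no constant extension. This proves~(\ref{simple:a}).

For (\ref{simple:b}) we must show that $\rhobar(\Frob_\infty)=g_sg_u$ lies in~$S$. The $\ell$-element $g_u$ does. The elements $g_s$ and $\overline g_\infty$ of $G^\varphi$ are conjugate in $G$ and have connected centralisers. By Lang's theorem they are conjugate in~$G^\varphi$. Finally, $\overline g_\infty$ lies in $S$ because it is the image of $\prod_{\alpha>0}\alpha^\vee(\sqrt p)\in\Gsc^\varphi$.
\end{proof}

If $\Gamma\subseteq G^\varphi$ with $\varphi=\theta_1\Fr^k$, then $\varphi$ fixes all the classes in~\eqref{eq:cheb}. As reduction is injective on the $m$-torsion of~$T$, this gives
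\begin{equation}\label{eq:twist}
\Fr^k\pibar=\theta_1^{-1}\pibar\qquad\text{and}\qquad s^{\ell^k}=\gamma(s)\ \text{ for some }\gamma\in W\theta_1^{-1}.
\end{equation}
For the converse direction we use the following lemma.

\begin{lem}\label{lem:classes}
Let $\ell>z$, let $\theta_1,\theta'$ be graph automorphisms and let $k,k'\ge1$. Suppose that $\Fr^{k'}\cl(g)=\theta'\cl(g)$ for all $g\in S(\theta_1,\ell^k)$. Then:
\begin{enumerate}[(a)]
\item\label{classes:a} $k\le k'$;
\item\label{classes:b} if $\theta'\ne1$, then $\theta_1\ne1$.
\end{enumerate}
\end{lem}

\begin{proof}
(\ref{classes:a}) A Frobenius map with parameter $q$ fixes exactly $q^n$ semisimple classes of a semisimple group of rank~$n$, and each of them contains a fixed point \cite[\S14]{St}. At most $z$ classes of $\Gsc$ lie above a class of~$G$. So $\cl$ takes at least $\ell^{kn}/z$ values on $S(\theta_1,\ell^k)$. By assumption it takes at most $\ell^{k'n}$ values. As $\ell>z$, we get $k\le k'$.

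(\ref{classes:b}) Suppose that $\theta_1=1$. Then $\theta'$ fixes $\cl(g)$ for all $g\in S(1,\ell)$. The fundamental characters identify the semisimple classes of $\Gsc(\FF_\ell)$ with~$\FF_\ell^n$. In these coordinates $\theta'$ acts by a non-trivial permutation, and each element $\zeta$ of the centre of $\Gsc(\Fbar_\ell)$ by a diagonal matrix. So $\FF_\ell^n$ is the union of the proper subspaces $\{x\mid\theta'x=\zeta x\}$. There are at most $z<\ell$ of them, a contradiction.
\end{proof}

\section{Realising the simple groups}\label{sec:IGP}

We now prove the three theorems, starting with those in which $\ell$ is fixed. Throughout, $M_0$ is the integer of Proposition~\ref{prop:count}.

\begin{proof}[Proof of Theorem~\ref{thm:main2}]
We may assume that $D$ is even. Apply Proposition~\ref{prop:type} with $c=1$, obtaining $s$ and~$j$. Choose a place $\lambda$ above~$\ell$, and an element $\sigma$ of its decomposition group that induces $\Fr$ on the residue field. Then $\sigma(s)=s^\ell$. Proposition~\ref{prop:symmetry}, applied to~$\sigma^j$, gives an eigensystem $\pi$ of type $s$ and an integer $N$ prime to $a$ such that
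\begin{equation}\label{eq:sym}
\Fr^{jN}\pibar=\theta^N\pibar.
\end{equation}

Apply Proposition~\ref{prop:image}. As $\ell>3$, we may assume that $\varphi=\theta_1\Fr^k$. By \eqref{eq:twist} and Proposition~\ref{prop:type}(\ref{type:b}), we have $D\mid k$ and $\theta_1\in\langle\theta\rangle$. If $a>1$, then $\theta^N\ne1$, so $\theta_1\ne1$ by \eqref{eq:cheb}, \eqref{eq:sym} and Lemma~\ref{lem:classes}(\ref{classes:b}). Thus $\theta_1$ has order $a$ in all cases. As $k$ is even, $p$ is a square in~$\FF_{\ell^k}$. Lemma~\ref{lem:simple}(\ref{simple:b}) shows that $\Gamma\cong X(\ell^k)$ is regular over $\FF_p(t)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main3}]
Again let $D$ be even. Apply Proposition~\ref{prop:type} with $\theta=1$ and $c=|W|$. By Proposition~\ref{prop:count}(\ref{count:b}) there is an eigensystem of type~$s$, and Proposition~\ref{prop:image} applies to it at any place above~$\ell$.

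If $\varphi$ were of Suzuki--Ree type, we could apply \eqref{eq:twist} to $\varphi^2=\Fr^k$ with $k$ odd. This contradicts Proposition~\ref{prop:type}(\ref{type:b}). So $\varphi=\theta_1\Fr^k$, and the same proposition gives $\theta_1=1$ and $D\mid k$. Lemma~\ref{lem:simple}(\ref{simple:a}) finishes the proof.
\end{proof}

For Theorem~\ref{thm:main1} we keep one eigensystem and vary the prime. The exact exponent is obtained by passing to a power of a Galois element, compare \cite[Proposition~7.2]{DW}.

\begin{proof}[Proof of Theorem~\ref{thm:main1}]
Apply Proposition~\ref{prop:type} with $c=1$, $D=d$ and an auxiliary prime $\ell_0\ne p$. We obtain $j$ and a type~$s$, whose order $m$ is prime to~$2p\ell_0$. Choose $\sigma\in\Gal(\Qbar/\QQ)$ that fixes $\sqrt p$ and acts on $\mu_m$ as the $\ell_0$-th power. By Proposition~\ref{prop:symmetry}, there is an eigensystem $\pi$ of type $s$ with $\sigma^{jN}\pi=\theta^N\pi$, where $N$ is prime to~$a$.

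Let $f\ge1$ be minimal with $\sigma^f\pi\in\langle\theta\rangle\pi$, and write $\sigma^f\pi=\theta'\pi$. Then $f$ divides~$jN$. No non-trivial graph automorphism fixes~$\pi$, so $\theta^N$ is a power of~$\theta'$. Hence $\theta'$ has order~$a$.

Let $L$ be a finite Galois extension of $\QQ$ that contains $\mu_m$, $\sqrt p$ and the field of definition of~$\pi$. The orbit of $\pi$ under $\Gal(L/\QQ)\times\langle\theta\rangle$ is finite. So its members have distinct reductions at all places of $L$ above almost all primes. Consider only such primes, and only those that are large, prime to $m$ and unramified in~$L$. For $b\mid f$, let $\calL_b$ be the set of those among them that have a place $\lambda$ whose Frobenius on $L$ is~$\sigma^b$. By Chebotarev's theorem, $\calL_b$ has positive density.

Let $\ell\in\calL_b$, and apply Proposition~\ref{prop:image} to $\pi$ and~$\lambda$, with $\varphi=\theta_1\Fr^k$. We claim that
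\begin{equation}\label{eq:claim}
d\mid f,\qquad k=f/b,\qquad\theta_1=\theta'^{-1}.
\end{equation}
We have $\ell\equiv\ell_0^b\pmod m$. So \eqref{eq:twist} and Proposition~\ref{prop:type}(\ref{type:b}) give $d\mid bk$ and $\theta_1\in\langle\theta\rangle$. By \eqref{eq:twist} again, $\sigma^{bk}\pi$ and $\theta_1^{-1}\pi$ have the same reduction. They are therefore equal, and $f\mid bk$. On the other hand $\Fr^{f/b}\pibar=\theta'\pibar$, so $k\le f/b$ by \eqref{eq:cheb} and Lemma~\ref{lem:classes}(\ref{classes:a}). Thus $bk=f$ and $\theta_1^{-1}\pi=\theta'\pi$, which proves~\eqref{eq:claim}.

Since $\calL_1$ is not empty, $d$ divides~$f$, and we may take $b=f/d$. For every $\ell\in\calL_{f/d}$ we then have $k=d$, and $\theta_1$ has order~$a$. Moreover $p$ is a square modulo~$\ell$, because $\sigma$ fixes~$\sqrt p$. By Lemma~\ref{lem:simple}(\ref{simple:b}), the group $\Gamma\cong X(\ell^d)$ is regular over $\FF_p(t)$.
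\end{proof}

\end{document}
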